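\documentclass[10pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=cyan,linkcolor=magenta]{hyperref}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\intr}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\title[Approximating leaves by closed surfaces]{Calegari's approximation question for taut foliations via domains of discontinuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer a question from Calegari's 2002 problem list by showing that every leaf of a taut foliation of a closed, oriented, hyperbolic $3$--manifold is a limit of closed, immersed, $\pi_1$--injective surfaces. The statement fails if the hyperbolicity hypothesis is dropped. More generally, we show that every $\pi_1$--injective immersion of a compact surface with boundary into such a manifold extends to a quasi-Fuchsian immersion of a closed surface. In particular, every finitely generated free subgroup of the fundamental group lies in a closed surface subgroup. The closed surfaces are found in the conformal boundaries of subgroups whose limit sets are controlled by separability.
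\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Taut foliations and essential laminations have long served as substitutes for closed incompressible surfaces in $3$--manifolds. Their leaves are $\pi_1$--injective, and they are present in many manifolds that are not Haken. Since the work of Kahn and Markovi\'c \cite{KM12}, we also know that every closed hyperbolic $3$--manifold contains a large supply of closed \emph{immersed} $\pi_1$--injective surfaces. This article shows that the supply is large enough to reproduce any compact piece of any leaf.

\subsection{Motivation}

Call a map of a connected surface into a $3$--manifold $M$ \emph{essential} if it is $\pi_1$--injective. By Novikov's theorem \cite{Nov65}, the leaves of a taut foliation are essential. Gabai and Oertel \cite{GO89} proved the same for essential laminations. We assume throughout that leaves are smoothly immersed.

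The simplest taut foliations are fibrations over the circle, whose leaves are already closed. Next come the foliations defined by nonsingular closed $1$--forms, which can be perturbed to fibrations \cite{Tis70}. For a general taut foliation no such perturbation is available. Indeed, $M$ may contain no closed embedded incompressible surface at all. In the section on immersed objects of his problem list, Calegari asked whether immersed surfaces can do the job. We paraphrase his question.

\begin{question}[Calegari \cite{Cal03}]\label{q:main}
Let $\lambda$ be a leaf of a taut foliation of $M$, and let $p\in\lambda$. Are there closed surfaces $S_i$, points $p_i\in S_i$, and essential immersions $g_i\colon S_i\to M$ such that the balls of radius $r_i\to\infty$ about the $p_i$ converge on compact sets to $(\lambda,p)$?
\end{question}

We read convergence in the usual pointed sense: each compact subsurface $K\subset\lambda$ containing $p$ embeds in $S_i$ for large $i$, with $p$ going to $p_i$, and the compositions $K\to S_i\to M$ converge to the inclusion.

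The content of the question lies in the topology of $\lambda$. A disk can be incorporated into any closed essential surface by a homotopy. For a general subsurface $K$, one has to find a closed surface subgroup of $\pi_1(M)$ containing the free group $\pi_1(K)$, and containing it as the group of a subsurface of the given type. It is not enough to capture a finite index subgroup of $\pi_1(K)$. Moreover, $K$ need not be close to totally geodesic.

\subsection{Results}

Our first theorem answers Question~\ref{q:main} for hyperbolic manifolds, with agreement on compact sets in place of convergence. We call an essential map of a closed surface \emph{quasi-Fuchsian} if the image of its fundamental group is convex cocompact. The surface is allowed to be nonorientable.

\begin{theorem}[Approximation of leaves]\label{th:leaves}
Let $M$ be a closed, oriented, hyperbolic $3$--manifold, and let $\lambda$ be a noncompact leaf of a taut foliation or essential lamination of $M$. Every compact subset of $\lambda$ lies in a compact subsurface $K\subset \lambda$ whose inclusion extends to a quasi-Fuchsian immersion $S\to M$ of a closed surface $S\supset K$.

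In particular, Question~\ref{q:main} has a positive answer for every leaf of every taut foliation of $M$.
\end{theorem}

Some hypothesis on $M$ is needed. In Proposition~\ref{prop:seifert} we give a taut foliation of a circle bundle for which the answer is negative for every leaf.

The only property of $\lambda$ that Theorem~\ref{th:leaves} uses is that it is essential. The general statement is the following.

\begin{theorem}[Closing up essential surfaces]\label{th:extend}
Let $M$ be a closed, oriented, hyperbolic $3$--manifold, let $K$ be a compact connected surface with nonempty boundary, and let $f\colon K\to M$ be essential. Then $f$ extends to a quasi-Fuchsian map $g\colon S\to M$ of a closed connected surface $S\supset K$. If $K$ is orientable, then $S$ can be taken orientable. If $f$ is an immersion, then $g$ can be taken to be an immersion.
\end{theorem}

Applying this to a surface with the appropriate free fundamental group, or to an annulus, gives:

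\begin{corollary}\label{cor:free}
For $M$ as above, every finitely generated free subgroup of $\pi_1(M)$ is contained in a closed quasi-Fuchsian surface subgroup. Every nontrivial conjugacy class of $\pi_1(M)$ is represented by a simple closed curve on a closed immersed quasi-Fuchsian surface.
\end{corollary}

For cooriented foliations, the approximating surfaces can be chosen to be leaves themselves, after passing to a finite cover.

\begin{theorem}[Approximation by compact leaves]\label{th:depth}
Let $\lambda$ be a noncompact leaf of a cooriented taut foliation of a closed, oriented, hyperbolic $3$--manifold $M$. Every compact subset of $\lambda$ lies in a compact subsurface $K\subset\lambda$ that lifts homeomorphically into a compact leaf of a taut, finite depth foliation of some finite cover of $M$.
\end{theorem}

\subsection{Finding surfaces in the sphere at infinity}

Write $M=\HH^3/\Gamma$. The theorems above all come from one statement about the action of $\Gamma$ on $S^2=\partial\HH^3$.

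\begin{theorem}[Exhausting invariant disks]\label{th:disks}
Let $F<\Gamma$ be a finitely generated free subgroup, possibly trivial. Let $D\subset S^2$ be an $F$--invariant, connected, simply connected open set whose complement has more than one point, and let $P\subset D$ be compact. Then there is a closed orientable quasi-Fuchsian surface subgroup $\Sigma$, with $F<\Sigma<\Gamma$, whose domain of discontinuity has a component $\Omega_0$ satisfying
\[
P\subset\Omega_0\subset D .
\]
Consequently, $\partial D$ is a Hausdorff limit of limit sets of such subgroups.
\end{theorem}

The last sentence gives control of the surface subgroups themselves, independent of any choice of immersion. It applies, for example, when $D$ is a complementary disk of the limit set of a quasi-isometrically embedded leaf.

Here is the idea of the proof. We cover the complement of $D$, away from the limit set of $F$, by an $F$--periodic family of small disks bounded by limit sets of Kahn--Markovi\'c surfaces. Let $\Delta$ be generated by $F$ and deep finite index subgroups of these surface groups. The disks overlap, so the limit set of $\Delta$ is connected. Hence every component of its domain of discontinuity is the universal cover of a closed surface. What needs proof is that the limit set of $\Delta$ misses $P$. For this we cover $P$ by a second family of disks and use the corresponding surfaces as barriers. Separability keeps the barriers disjoint from a connected $\Delta$--invariant set. We never need to determine the algebraic structure of $\Delta$.

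The argument gives no bound on the genus or the quasiconformal constant of the resulting surfaces.

\subsection{Connections to the literature}

The surfaces of Kahn--Markovi\'c \cite{KM12} are nearly geodesic. Liu and Markovi\'c \cite{LM15} developed a relative version of their construction. They show that every rationally null-homologous $\pi_1$--injective multicurve bounds an essential surface, with the boundary of the surface covering the multicurve with some degree. Sun \cite{Sun15} uses this to build $\pi_1$--injective $2$--complexes out of long, nearly geodesic pieces. In Theorem~\ref{th:extend}, by contrast, an arbitrary essential subsurface is prescribed and is kept with degree one.

The strategy of producing closed surfaces as boundary components of a manifold assembled from crossing quasi-Fuchsian pieces is due to Masters--Zhang \cite{MZ08} and Baker--Cooper \cite{BC15}, and is also used by Cooper--Futer \cite{CF19}. These authors control the assembled manifold with convex combination theorems. We use barriers, together with Minasyan's theorem on separable products \cite{Min06}, which applies thanks to the work of Agol \cite{Ago13} and Haglund--Wise \cite{HW08}. A combination theorem, that of Gitik \cite{Git99}, is needed only for nonorientable $K$.

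When $F$ is trivial, Theorem~\ref{th:disks} implies that limit sets of surface subgroups are dense among Jordan curves. We make no claim of priority for this special case. The applications depend on keeping the whole group $F$.

\section{Background}

Except in Section~\ref{sec:seifert}, $M=\HH^3/\Gamma$ is a closed, oriented, hyperbolic $3$--manifold. Thus $\Gamma$ is torsion-free and word hyperbolic.

\subsection{Subgroups and their limit sets}

For $G<\Gamma$, let $\Lambda(G)\subset S^2$ be the limit set and $\Omega(G)=S^2\ssm\Lambda(G)$ the domain of discontinuity. Set
\[
M_G=\HH^3/G,\qquad \ol M_G=(\HH^3\cup\Omega(G))/G .
\]
The group $G$ is \emph{convex cocompact} if $\ol M_G$ is compact. Equivalently, $G$ is quasiconvex in $\Gamma$, or $G$ acts cocompactly on the convex hull of $\Lambda(G)$.

We will use the \emph{convergence property}: every sequence of distinct elements of $G$ has a subsequence converging to a point $a\in\Lambda(G)$, uniformly on compact subsets of $(\HH^3\cup S^2)\ssm\{b\}$, for some $b\in\Lambda(G)$. In particular, a closed $G$--invariant subset of $S^2$ with at least two points contains $\Lambda(G)$.

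The next statement combines the tameness theorem \cite{Ago04,CG06} with Canary's covering theorem \cite{Can96}.

\begin{theorem}[Subgroup dichotomy]\label{th:tame}
If a finitely generated subgroup $G<\Gamma$ is not convex cocompact, then $G$ is virtually a closed surface group and $\Lambda(G)=S^2$.
\end{theorem}

So a finitely generated $G$ is convex cocompact whenever $\Omega(G)\neq\emptyset$, and also whenever $G$ is free. In the free case, $\ol M_G$ is a handlebody and $\Lambda(G)$ is totally disconnected. We regard a ball as a handlebody of genus zero.

If $G$ is convex cocompact and isomorphic to the fundamental group of a closed orientable surface of genus at least two, we call $G$ a \emph{closed quasi-Fuchsian subgroup}. Then $\Lambda(G)$ is a Jordan curve, and $G$ preserves both of its complementary disks.

\begin{theorem}[Kahn--Markovi\'c]\label{th:KM}
For every $p\in S^2$ and every neighborhood $W$ of $p$, there is a closed quasi-Fuchsian subgroup $H<\Gamma$ and a component $E$ of $\Omega(H)$ with $p\in E$ and $\ol E\subset W$.
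\end{theorem}

Indeed, the surfaces of \cite{KM12} are ubiquitous: any two disjoint closed round disks are separated by the limit set of one of them. See \cite{BW12}, and \cite[Theorem 1.1]{CF19} for this formulation. Apply this to a small disk about $p$ and the exterior of a slightly larger one.

\subsection{Separability and combination}

A subset $A\subset\Gamma$ is \emph{separable} if it is closed in the profinite topology. That is, for every finite set $\Phi$ disjoint from $A$, there is a finite index normal subgroup $N\lhd\Gamma$ with $\Phi\cap AN=\emptyset$.

\begin{theorem}[Separability]\label{th:sep}
Let $G,G_1,\dots,G_s$ be quasiconvex subgroups of $\Gamma$.
\begin{enumerate}
\item $G$ is separable, and it is a retract of a finite index subgroup of $\Gamma$ \cite{Ago13,HW08}.
\item The product $G_1G_2\cdots G_s$ is separable \cite[Theorem 1.1]{Min06}.
\end{enumerate}
\end{theorem}

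Minasyan proves (2) for every hyperbolic group whose quasiconvex subgroups are separable.

We also use \emph{Scott's criterion} \cite{Sco78}. Suppose that $\Sigma$ acts freely and properly discontinuously on a manifold $Z$, that $G<\Sigma$ is separable in $\Sigma$, and that $C\subset Z/G$ is compact. Then there is a finite index subgroup $\Sigma'$ with $G<\Sigma'<\Sigma$ such that $C$ embeds in $Z/\Sigma'$. It then embeds in $Z/\Sigma''$ for every $\Sigma''$ with $G<\Sigma''<\Sigma'$.

\begin{theorem}[Gitik {\cite[Theorem 1]{Git99}}]\label{th:gitik}
Let $A,B<\Gamma$ be quasiconvex, and let $I=A\cap B$. There is a finite set $\Phi\subset\Gamma\ssm I$ with the following property. If $I<A_1<A$ and $I<B_1<B$, and both $A_1$ and $B_1$ are quasiconvex and disjoint from $\Phi$, then the natural map $A_1*_IB_1\to\Gamma$ is injective with quasiconvex image.
\end{theorem}

Here $\Phi$ consists of the elements outside $I$ whose word length is below a constant depending on $A$ and $B$.

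\section{Barriers and invariant disks}

In this section we prove Theorem~\ref{th:disks}.

\subsection{Keeping a limit set away from a compact set}

For an open set $E\subset S^2$, let $U(E)\subset\HH^3$ be the union of the open half-spaces whose open ideal disks lie in $E$. Suppose that $C\subset S^2$ is a Jordan curve with complementary disks $E$ and $E^*$, and let $Z\subset\HH^3$ be its convex hull. An open round disk missing $C$ lies in $E$ or in $E^*$, and disjoint round disks bound disjoint half-spaces. Hence
\begin{equation}\label{eq:sides}
\HH^3\ssm Z=U(E)\sqcup U(E^*),
\end{equation}
and both sets on the right are open.

\begin{lemma}[Barrier lemma]\label{lem:barrier}
Let $F,H_1,\dots,H_m$ be convex cocompact subgroups of $\Gamma$, with $m\ge1$ and $\Lambda(H_i)\subset\Omega(F)$ for each $i$. Let $P\subset S^2$ be a compact set disjoint from
\[
X=\Lambda(F)\cup\bigcup_{i=1}^m F\cdot\Lambda(H_i).
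\]
Then there is a finite index normal subgroup $N\lhd\Gamma$ such that the limit set of
\[
\Delta=\langle F,\ H_1\cap N,\dots,H_m\cap N\rangle
\]
is disjoint from $P$.
\end{lemma}

\begin{proof}
Fix finite generating sets for $F$ and the $H_i$. Choose a closed ball $B\subset\HH^3$ that meets its translate by each of these generators. Then $FB$ and each $H_iB$ are connected, and so is
\[
Y=\bigcup_{i=1}^m FH_iB .
\]

We first check that $Y$ accumulates in $S^2$ only on $X$. Suppose $f_ny_n\to\xi\in S^2$, with $f_n\in F$ and $y_n\in H_iB$ for a fixed $i$. After passing to a subsequence, the $f_n$ are either all equal or all distinct. In the first case, $\xi\in F\cdot\Lambda(H_i)$. In the second, the closure of $H_iB$ in $\HH^3\cup S^2$ is a compact set missing $\Lambda(F)$, so $\xi\in\Lambda(F)$ by the convergence property.

Each point of $P$ therefore lies in an open round disk whose closed half-space misses $Y$. Apply Theorem~\ref{th:KM} inside these disks and use compactness of $P$. We obtain closed quasi-Fuchsian subgroups $T_1,\dots,T_k$ and components $E_j$ of $\Omega(T_j)$ such that
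\[
P\subset E_1\cup\dots\cup E_k\qquad\text{and}\qquad Y\subset U(E_j^*)\ \text{ for all } j .
\]
Let $Z_j$ be the convex hull of $\Lambda(T_j)$, and write $Z_j=T_jA_j$ with $A_j$ compact. The set
\[
\Phi_j=\{g\in\Gamma : gB\cap A_j\ne\emptyset\}
\]
is finite. It is disjoint from $T_jFH_i$, because $T_jFH_iB\subset T_jY$ misses $Z_j$. By Theorem~\ref{th:sep}(2), there is a single finite index normal subgroup $N\lhd\Gamma$ with
\begin{equation}\label{eq:N}
\Phi_j\cap T_jFH_iN=\emptyset\qquad\text{for all } i,j .
\end{equation}

Define $\Delta$ using this $N$, and note that $\Delta<FN$. We claim that $\Delta Y$ misses each $Z_j$. If not, then $\gamma hB$ meets $tA_j$ for some $\gamma\in FN$, $h\in H_i$ and $t\in T_j$. Thus $t^{-1}\gamma h\in\Phi_j$. But $t^{-1}\gamma h\in T_jFH_iN$ since $N$ is normal, contradicting \eqref{eq:N}.

Next, $\Delta Y$ is connected. Indeed, $Y$ is connected and $F$--invariant, and for $h\in H_i\cap N$ the intersection $hY\cap Y$ contains $H_iB$. By \eqref{eq:sides}, we conclude that $\Delta Y\subset U(E_j^*)$. Every point of $E_j$ has a neighborhood in $\HH^3\cup S^2$ that meets $\HH^3$ inside $U(E_j)$. So the $\Delta$--orbit of a point of $Y$ does not accumulate on $E_j$, and $\Lambda(\Delta)\cap P=\emptyset$.
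\end{proof}

\subsection{Proof of Theorem~\ref{th:disks}}

Let $J=S^2\ssm D$. Since $D$ is simply connected, $J$ is a continuum. It is $F$--invariant and has more than one point, so it contains $\Lambda(F)$. As $\Lambda(F)$ is totally disconnected, $J$ also meets $\Omega(F)$.

Enlarge $P$ within $D$ so that it is nonempty, compact and connected, and so that it meets its translate by each element of a finite generating set of $F$. Then $FP\subset D$ is connected, and it is closed in $\Omega(F)$. Hence $V=\Omega(F)\ssm FP$ is an $F$--invariant open neighborhood of $J\cap\Omega(F)$.

\smallskip
\emph{Step 1: a periodic family of disks.}
The quotient $(J\cap\Omega(F))/F$ is compact. By Theorem~\ref{th:KM}, there are closed quasi-Fuchsian subgroups $H_1,\dots,H_m$ and components $D_i$ of $\Omega(H_i)$ such that each $D_i$ meets $J$, each $\ol D_i$ lies in $V$, and the family
\[
\mc D=\{fD_i : f\in F,\ 1\le i\le m\}
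\]
covers $J\cap\Omega(F)$. A compact subset of $\Omega(F)$ meets only finitely many members of $\mc D$. So each member lies in one that is maximal under inclusion. Discarding the orbits of the others, we may assume that no member of $\mc D$ properly contains another. By the convergence property, for each $\epsilon>0$ only finitely many members have diameter greater than $\epsilon$.

All of the closed disks $\ol E$, for $E\in\mc D$, miss a common point of $P$, so we may view them as lying in a plane. Two closed Jordan disks in the plane with disjoint boundaries are disjoint or nested. Therefore, for $E,E'\in\mc D$,
\begin{equation}\label{eq:overlap}
\ol E\cap\ol{E'}\neq\emptyset\quad\Longrightarrow\quad\partial E\cap\partial E'\neq\emptyset .
\end{equation}

\emph{Step 2: the compact set $X=\Lambda(F)\cup\bigcup_{E\in\mc D}\partial E$ is connected.}
Suppose that $X=X_1\sqcup X_2$ with both parts closed and nonempty. Each $\partial E$ lies in one of the parts. Let $X_k^+$ be the union of $X_k$ with all the disks $E\in\mc D$ whose boundaries lie in $X_k$. The sets $X_k^+$ are closed, because the diameters of the disks tend to zero. They are disjoint, by \eqref{eq:overlap} and the fact that the disks miss $\Lambda(F)$. They cover $J$. Finally, each one meets $J$, since it contains either a point of $\Lambda(F)$ or a member of $\mc D$. This contradicts the connectedness of $J$.

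\smallskip
\emph{Step 3: the group $\Delta$.}
The set $X$ is the one appearing in Lemma~\ref{lem:barrier}, and it misses $P$. Let $N$ and $\Delta$ be given by that lemma. Since $F<\Delta$, we have $FP\subset\Omega(\Delta)$. The group $\Delta$ is finitely generated, so it is convex cocompact by Theorem~\ref{th:tame}.

We have $X\subset\Lambda(\Delta)$, because $\Lambda(H_i\cap N)=\Lambda(H_i)$. The set $X$ is $F$--invariant, and $hX\cap X\supset\Lambda(H_i)$ for $h\in H_i\cap N$. By Step 2, $\Delta X$ is connected. Its closure is $\Lambda(\Delta)$, so $\Lambda(\Delta)$ is connected. Consequently, every component of $\Omega(\Delta)$ is simply connected and conformally a disk.

\smallskip
\emph{Step 4: the surface.}
Let $\Omega_0$ be the component of $\Omega(\Delta)$ containing $FP$, and let $\Sigma$ be its stabilizer in $\Delta$. Then $F<\Sigma$. The quotient $\Omega_0/\Sigma$ is a component of $\partial\ol M_\Delta$. So it is a closed orientable hyperbolic surface with fundamental group $\Sigma$. By Theorem~\ref{th:tame}, $\Sigma$ is quasi-Fuchsian. Since $\Omega_0/\Sigma$ is compact, $\Omega_0$ is closed as well as open in $\Omega(\Sigma)$, and so it is a component of $\Omega(\Sigma)$.

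For $E\in\mc D$, the connected set $\Omega_0$ misses $\partial E$. It is not contained in $E$, since it contains $P$. So it misses $E$. It also misses $\Lambda(F)$. Hence $\Omega_0\cap J=\emptyset$, that is, $\Omega_0\subset D$.

For the last assertion, fix $\epsilon>0$. Choose $P$ so that it contains all points of $D$ at distance at least $\epsilon$ from $\partial D$, and so that it comes within $\epsilon$ of every point of $\partial D$. If $P\subset\Omega_0\subset D$, then $\Lambda(\Sigma)=\partial\Omega_0$ is within Hausdorff distance $\epsilon$ of $\partial D$. \qed

\section{Closing up surfaces with boundary}

\subsection{Subsurfaces of the conformal boundary}

We first translate Theorem~\ref{th:disks} into a statement about subsurfaces. Let $F<\Gamma$ be finitely generated and free. Let $R\subset\partial\ol M_F=\Omega(F)/F$ be a compact connected subsurface with nonempty boundary, and suppose that $\pi_1(R)\to F$ is injective. Let $F_0$ be its image. Let $R^+$ be obtained by adding a closed exterior collar to $R$.

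The preimage of $R^+$ in $\Omega(F)$ has a component $\wt R^+$ with stabilizer $F_0$. It is a copy of the universal cover of $R^+$, and it is closed in $\Omega(F)$. Let $\wt R\subset\wt R^+$ be the preimage of $R$.

\begin{proposition}[Extending boundary subsurfaces]\label{prop:boundary}
There is a closed quasi-Fuchsian subgroup $\Sigma$ with $F_0<\Sigma<\Gamma$, and a component $\Omega_0$ of $\Omega(\Sigma)$, such that
\begin{enumerate}
\item $\wt R\subset\Omega_0$, and $R=\wt R/F_0$ embeds in the closed surface $\Omega_0/\Sigma$;
\item $\Lambda(\Sigma)\subset\Lambda(F)\cup\wt R^+$.
\end{enumerate}
Both properties pass to finite index subgroups of $\Sigma$ that contain $F_0$.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{th:disks} to the free group $F_0$, the domain $D=\intr\wt R^+$, and a compact set $P$ with $F_0P=\wt R$. We get $\Sigma$ and $\Omega_0$ with $\wt R\subset\Omega_0\subset D$. Then $\Lambda(\Sigma)=\partial\Omega_0\subset\ol D$, which gives (2). The compact surface $R$ lies in $\Omega_0/F_0$, and $F_0$ is separable by Theorem~\ref{th:sep}(1). Scott's criterion gives (1) after $\Sigma$ is replaced by a finite index subgroup containing $F_0$. Such a replacement changes neither $\Lambda(\Sigma)$ nor $\Omega_0$.
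\end{proof}

Now let $f\colon K\to M$ be as in Theorem~\ref{th:extend}, and set $F=f_*\pi_1(K)$. Let $\mc H$ be the $I$--bundle over $K$ with orientable total space. Both $\mc H$ and $\ol M_F$ are orientable handlebodies, and they have the same genus. Every automorphism of the fundamental group of a handlebody is induced by a homeomorphism, since Nielsen's generators are realized by swapping, flipping and sliding handles. So there is a homeomorphism
\begin{equation}\label{eq:h}
h\colon\mc H\to\ol M_F
\end{equation}
inducing the isomorphism $f_*\colon\pi_1(K)\to F$.

Let $R$ be the image under $h$ of a component of the $\partial I$--bundle. If $K$ is orientable, then $R$ is a copy of $K$ and $F_0=F$. Otherwise $R\to K$ is the orientation double cover, and $F_0$ has index two in $F$.

\begin{proposition}[Homotopy extension]\label{prop:homotopy}
There is a closed connected surface $S\supset K$ and a quasi-Fuchsian map $g\colon S\to M$ whose restriction to $K$ is homotopic to $f$. If $K$ is orientable, then so is $S$.
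\end{proposition}

\begin{proof}
Take $\Sigma$ and $\Omega_0$ from Proposition~\ref{prop:boundary}.

\smallskip
\emph{Orientable case.}
Let $S=\Omega_0/\Sigma$, which contains $R\cong K$, and let $g$ induce the inclusion $\Sigma<\Gamma$. The maps $g|_K$ and $f$ induce conjugate homomorphisms on fundamental groups. They are homotopic because $M$ is aspherical.

\smallskip
\emph{Nonorientable case.}
Choose $a\in F\ssm F_0$. The sets $\wt R^+$ and $a\wt R^+$ are disjoint. By Proposition~\ref{prop:boundary}(2), the limit set of $I=\Sigma\cap a\Sigma a^{-1}$ lies in $\Lambda(F)=\Lambda(F_0)$. Since $F_0<I$, the two groups have the same limit set. The nontrivial group $F_0$ acts cocompactly on the convex hull of this set, so it has finite index in $I$. Using separability of $F_0$, replace $\Sigma$ by a finite index subgroup that contains $F_0$ and misses the other cosets of $F_0$ in $I$. Now
\[
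\Sigma\cap a\Sigma a^{-1}=F_0 .
\]

Let $\Phi$ be the finite set that Theorem~\ref{th:gitik} associates to $\Sigma$ and $a\Sigma a^{-1}$. By separability again, there is a finite index subgroup $\Sigma_1<\Sigma$ that contains $F_0$ and misses $\Phi\cup a^{-1}\Phi a$. Then $\Sigma_1*_{F_0}a\Sigma_1a^{-1}$ embeds in $\Gamma$ as a quasiconvex subgroup. This amalgam is the kernel of the homomorphism
\[
G=\Sigma_1*_{F_0}F\longrightarrow F/F_0\cong\Z/2
\]
that kills $\Sigma_1$. So the natural map $G\to\Gamma$ has kernel of order at most two. As $G$ is torsion-free, this map is injective. Its image is quasiconvex.

Let $Q$ be the complement of $\intr R$ in $\Omega_0/\Sigma_1$. Form a $2$--complex $L$ from $\Omega_0/\Sigma_1$ by collapsing $R$ onto $K$ along the double covering. Then $\pi_1(L)=G$ by van Kampen's theorem. We have $L=Q\cup K$, where exactly two boundary circles of $Q$ are glued homeomorphically to each boundary circle of $K$. No component of $Q$ is a disk, since $R$ is $\pi_1$--injective and is not itself a disk. So $K$ and all components of $Q$ have nonpositive Euler characteristic. Give each of them a flat or hyperbolic metric with geodesic boundary circles of length one, and glue by isometries. This makes $L$ locally $\mathrm{CAT}(0)$.

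Take two copies $K_1,K_2$ of $K$. For each boundary circle of $K$, glue one of the two corresponding circles of $\partial Q$ to $K_1$ and the other to $K_2$. The result is a closed surface. Let $S$ be its component containing $K_1$. Near a gluing circle, the natural map $S\to L$ is the inclusion of two out of three half-disks that share a geodesic edge. So $S\to L$ is a local isometric embedding. By \cite[Proposition II.4.14]{BH99}, it is $\pi_1$--injective and lifts to an isometric embedding of universal covers. Thus $\pi_1(S)$ is undistorted in $G$, hence quasiconvex in $\Gamma$. The composition of $S\to L$ with a map $L\to M$ inducing $G\to\Gamma$ is the required $g$, with $K=K_1$.
\end{proof}

\subsection{From maps to immersions}

There is a parity obstruction to extending an immersion over each component of $S\ssm K$. It disappears when there is only one component.

\begin{lemma}[Extending immersions]\label{lem:immersion}
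Let $K$ be a compact, connected, $\pi_1$--injective, proper subsurface of a closed connected surface $S$. Let $g\colon S\to M$ be a map such that $g|_K$ is homotopic to an immersion $f$. After replacing $S$ by a connected cover of degree at most two to which $K$ lifts, $g$ is homotopic to an immersion that equals $f$ on $K$.
\end{lemma}

\begin{proof}
We first arrange that $S\ssm K$ is connected. This already holds if $K$ is a disk. Otherwise, none of the components $Q_j$ of $S\ssm\intr K$ is a disk. So we can choose a class in
\[
H^1(S,K;\Z/2)=\bigoplus_jH^1(Q_j,\partial Q_j;\Z/2)\cong\bigoplus_jH_1(Q_j;\Z/2)
\]
all of whose coordinates are nonzero. It defines a double cover of $S$ in which $K$ has two lifts $K_1$ and $K_2$. Each $Q_j$ contains a path with endpoints on $\partial Q_j$ whose two lifts both join $K_1$ to $K_2$. Hence every component of the preimage of $Q_j$ meets $K_2$. It follows that the cover is connected, and so is the complement of $K_1$.

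Now assume that $S\ssm K$ is connected. Extend $f$ to an immersion of a neighborhood of $K$, and homotope $g$ to agree with it there. Consider the bundle over $S$ of injective linear maps $TS\to g^*TM$. Its fiber is homotopy equivalent to $\mathrm{SO}(3)$. The only obstruction to extending the section $df$ from $K$ to $S$ lies in $H^2(S,K;\Z/2)$. Since $S\ssm K$ is connected, this group maps isomorphically to $H^2(S;\Z/2)$. The image of the obstruction is the obstruction to finding any section over $S$. That vanishes, because $TM$ is trivial and every closed surface immerses in $\R^3$.

So $df$ extends to a bundle monomorphism covering $g$. By the relative form of Hirsch's immersion theorem \cite{Hir59}, $g$ is homotopic, relative to $K$, to an immersion.
\end{proof}

\subsection{Proofs of Theorem~\ref{th:extend} and Theorem~\ref{th:leaves}}

For Theorem~\ref{th:extend}, take $g$ from Proposition~\ref{prop:homotopy}, and homotope it to agree with $f$ on $K$. If $f$ is an immersion, apply Lemma~\ref{lem:immersion}. Passing to a double cover preserves orientability and the quasi-Fuchsian property.

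For Theorem~\ref{th:leaves}, enclose the given compact set in a compact connected subsurface of $\lambda$, and add all complementary components that are closed disks. The result $K$ is $\pi_1$--injective in $\lambda$, and so it is essential in $M$. Its boundary is nonempty since $\lambda$ is noncompact. Now apply Theorem~\ref{th:extend} to the inclusion of $K$.

To answer Question~\ref{q:main}, let $K_i$ contain the ball of radius $i+1$ about $p$ in $\lambda$, and let $S_i\supset K_i$ be the resulting closed surface with the pulled back metric. Then $S_i$ and $\lambda$ have the same ball of radius $i$ about $p$, immersed in $M$ in the same way. If $\lambda$ is compact, take $S_i=\lambda$. \qed

\section{Compact leaves, and the role of hyperbolicity}

\subsection{Subsurfaces of leaves are unknotted}

To prove Theorem~\ref{th:depth}, we must replace the homotopy in Proposition~\ref{prop:homotopy} by an isotopy. Let $\lambda$ be a noncompact leaf of a cooriented taut foliation. Let $K\subset\lambda$ be compact, connected and $\pi_1$--injective, and set $F=\pi_1(K)$.

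The lift $\wt\lambda\subset\HH^3$ preserved by $F$ is a properly embedded plane \cite{Nov65}. So $\lambda_F=\wt\lambda/F$ is a properly embedded two-sided surface in $M_F$. The surface $K$ lifts to a compact core of $\lambda_F$, and the rest of $\lambda_F$ is a union of half-open annuli. Let $\mc H=K\times[-1,1]\subset M_F$ be a product neighborhood with $\mc H\cap\lambda_F=K\times\{0\}$.

\begin{lemma}[Unknottedness]\label{lem:unknotted}
The closure $W$ of $\ol M_F\ssm\mc H$ is homeomorphic to $\partial\mc H\times I$.
\end{lemma}

\begin{proof}
If $K$ is a disk, this is the Schoenflies theorem, so assume it is not. The plane $\wt\lambda$ cuts $\HH^3$ into two pieces. They are contractible, by van Kampen's theorem and the Mayer--Vietoris sequence. Each is $F$--invariant, since the foliation is cooriented. So $\lambda_F$ cuts $M_F$ into two pieces, and the inclusion of $K$ into either one is a homotopy equivalence.

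Remove $\mc H$ from these two pieces and take closures, obtaining $W^+$ and $W^-$. Then $W\cap M_F=W^+\cup W^-$, and $W^+\cap W^-=\lambda_F\ssm\intr K$. The curves $\partial K$ likewise cut $\partial\mc H$ into two copies of $K$. The inclusions of these copies into $W^\pm$ are homotopy equivalences, as is the inclusion of $\partial K$ into $W^+\cap W^-$. It follows that $\partial\mc H\to W$ is a homotopy equivalence. Since $W$ is compact and contains no fake ball, it is a product \cite[Theorem 10.2]{Hem76}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:depth}]
Choose $K$ as above, containing the given compact set. By Lemma~\ref{lem:unknotted}, the homeomorphism $h$ in \eqref{eq:h} can be obtained by expanding $\mc H$ across $W$. Let $R=h(K\times\{1\})$. Then $K$ is isotopic in $M_F$ to the surface obtained by pushing $R$ inward along a collar of the boundary.

Take $\Sigma$ and $\Omega_0$ from Proposition~\ref{prop:boundary}. Push $\Omega_0/\Sigma$ into $M_\Sigma$ along a collar, obtaining an embedded closed surface $S_0$. This collar lifts to a collar of the open subset $\Omega_0/F$ of $\partial\ol M_F$. So the preimage of $S_0$ in $M_F$ contains a pushed in copy $R_0$ of $R$. There is an ambient isotopy of $M_F$ carrying $R_0$ to $K$. We may take it to be supported in the interior of a compact set $C\supset R_0\cup K$.

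By Scott's criterion, $C$ embeds in $M_{\Sigma_1}$ for some finite index subgroup $\Sigma_1<\Sigma$ containing $F$. The isotopy then descends to $M_{\Sigma_1}$. Apply it to the preimage of $S_0$ in $M_{\Sigma_1}$. The result is an embedded closed orientable surface $S\subset M_{\Sigma_1}$ that contains $K$ and has fundamental group $\Sigma_1$.

By Theorem~\ref{th:sep}(1) and Scott's criterion, there is a finite index subgroup $\Gamma'<\Gamma$ that contains $\Sigma_1$ as a retract and for which $S$ embeds in $M'=\HH^3/\Gamma'$. The retraction gives a map $M'\to S$ that has degree one on $S$. Any closed oriented surface in $M'$ homologous to $S$ therefore maps to $S$ with degree one, and so has simplicial volume at least that of $S$. Thus $[S]\neq0$, and $S$ minimizes the Thurston norm in its homology class. Gabai's theorem \cite[Theorem 5.5]{Gab83} says that such a surface in a closed, oriented, irreducible $3$--manifold is a compact leaf of a taut, finite depth foliation. This completes the proof.
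\end{proof}

\subsection{A Seifert fibered counterexample}\label{sec:seifert}

\begin{proposition}\label{prop:seifert}
There is a cooriented taut foliation of a closed, oriented, aspherical $3$--manifold for which Question~\ref{q:main} has a negative answer for every leaf.
\end{proposition}

\begin{proof}
Let $B$ be a closed oriented surface of genus three. Pinch a handle to get a degree one map onto a closed hyperbolic surface of genus two. Let $\rho\colon\pi_1(B)\to\mathrm{PSL}_2(\R)$ be the resulting representation, and let $M\to B$ be the associated flat circle bundle. Its Euler number is $\pm2$. The horizontal foliation is cooriented, and it is taut because a fiber meets every leaf. The fundamental group of every leaf contains $\ker\rho$, which is a nonabelian free group.

Suppose that some leaf is a limit of closed essential surfaces $S_i$. Choose a compact connected $\pi_1$--injective subsurface $K$ of the leaf with $\pi_1(K)$ nonabelian. For large $i$, the composition $K\to S_i\to M$ is homotopic to the inclusion. So $\pi_1(S_i)$ contains a nonabelian free group, and hence $\chi(S_i)<0$. Then $\pi_1(S_i)$ has trivial center, so it meets the central fiber subgroup trivially and injects into $\pi_1(B)$. Its image is not free, and therefore has finite index. The pullback of the bundle to the corresponding finite cover of $B$ then has a section. This is impossible, since its Euler number is nonzero.
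\end{proof}

\begin{thebibliography}{Hem76}

\bibitem[Ago04]{Ago04} I.~Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

\bibitem[Ago13]{Ago13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[BC15]{BC15} M.~Baker and D.~Cooper, \emph{Finite-volume hyperbolic 3-manifolds contain immersed quasi-Fuchsian surfaces}, Algebr. Geom. Topol. \textbf{15} (2015), 1199--1228.

\bibitem[BW12]{BW12} N.~Bergeron and D.~Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. \textbf{134} (2012), 843--859.

\bibitem[BH99]{BH99} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Cal03]{Cal03} D.~Calegari, \emph{Problems in foliations and laminations of 3-manifolds}, Topology and geometry of manifolds, Proc. Sympos. Pure Math. \textbf{71}, Amer. Math. Soc., 2003, 297--335. arXiv:math/0209081.

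\bibitem[CG06]{CG06} D.~Calegari and D.~Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. \textbf{19} (2006), 385--446.

\bibitem[Can96]{Can96} R.~Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology \textbf{35} (1996), 751--778.

\bibitem[CF19]{CF19} D.~Cooper and D.~Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds}, Geom. Topol. \textbf{23} (2019), 241--298.

\bibitem[Gab83]{Gab83} D.~Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. \textbf{18} (1983), 445--503.

\bibitem[GO89]{GO89} D.~Gabai and U.~Oertel, \emph{Essential laminations in 3-manifolds}, Ann. of Math. \textbf{130} (1989), 41--73.

\bibitem[Git99]{Git99} R.~Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra \textbf{217} (1999), 65--72.

\bibitem[HW08]{HW08} F.~Haglund and D.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

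\bibitem[Hem76]{Hem76} J.~Hempel, \emph{3-Manifolds}, Ann. of Math. Studies \textbf{86}, Princeton University Press, 1976.

\bibitem[Hir59]{Hir59} M.~Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. \textbf{93} (1959), 242--276.

\bibitem[KM12]{KM12} J.~Kahn and V.~Markovi\'c, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012), 1127--1190.

\bibitem[LM15]{LM15} Y.~Liu and V.~Markovi\'c, \emph{Homology of curves and surfaces in closed hyperbolic 3-manifolds}, Duke Math. J. \textbf{164} (2015), 2723--2808.

\bibitem[MZ08]{MZ08} J.~Masters and X.~Zhang, \emph{Closed quasi-Fuchsian surfaces in hyperbolic knot complements}, Geom. Topol. \textbf{12} (2008), 2095--2171.

\bibitem[Min06]{Min06} A.~Minasyan, \emph{Separable subsets of GFERF negatively curved groups}, J. Algebra \textbf{304} (2006), 1090--1100.

\bibitem[Nov65]{Nov65} S.~P.~Novikov, \emph{The topology of foliations}, Trudy Moskov. Mat. Ob\v s\v c. \textbf{14} (1965), 248--278.

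\bibitem[Sco78]{Sco78} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. \textbf{17} (1978), 555--565.

\bibitem[Sun15]{Sun15} H.~Sun, \emph{Virtual domination of 3-manifolds}, Geom. Topol. \textbf{19} (2015), 2277--2328.

\bibitem[Tis70]{Tis70} D.~Tischler, \emph{On fibering certain foliated manifolds over $S^1$}, Topology \textbf{9} (1970), 153--154.

\end{thebibliography}

\end{document}
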